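\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\dv}{\,\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Unitarily invariant convex bodies with constant tangent sections:\\ a negative answer to the Barker--Larman problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study convex bodies that contain the unit ball in their interior, together with their sections by the hyperplanes tangent to that ball. Barker and Larman asked whether the volumes of these sections determine the body. We prove that they do not, even when all the volumes are equal: in $\R^4$ there are origin-symmetric convex bodies with real-analytic boundary and constant tangent sections that are not balls. Such bodies accumulate at every centred ball of radius larger than one, and their section volumes fill a set of positive measure in every interval. They are unitarily invariant sets of Hermitian $2\times2$ matrices. The derivative principle of random matrix theory turns the condition on the sections into a difference equation, which we solve by a Newton iteration with small divisors.
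\end{abstract}

\section{Introduction}

\subsection{Introductory Remarks}

Recovering a convex body from the volumes of its sections is a basic task of geometric tomography~\cite{Gardner}. By the theorem of Minkowski and Funk, an origin-symmetric convex body is determined by the volumes of its sections through the origin. Much less is known when the hyperplanes miss the origin. In 2001 Barker and Larman~\cite{BL} posed the following problem, in which $B$ is the Euclidean unit ball of $\R^n$.

\begin{quote}
Let $K,L\subset\R^n$ be convex bodies containing $B$ in their interiors. Suppose that $\mathrm{vol}_{n-1}(K\cap \Pi)=\mathrm{vol}_{n-1}(L\cap \Pi)$ for every hyperplane $\Pi$ tangent to $B$. Does $K=L$ follow?
\end{quote}

We call the sets $K\cap\Pi$ the \emph{tangent sections} of $K$. The first case of the problem is that of a ball $L$ concentric with $B$: must a body whose tangent sections all have the same volume be a ball? In the plane the answer to this case is yes~\cite{BL}. Uniqueness also holds among polytopes~\cite{Yaskin}, and in several variants with additional data~\cite{KO,YZ}.

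Two recent works concern dimension four. Haddad and Ryabogin~\cite{HR} showed that a symmetric body of revolution with constant tangent sections is a ball, provided the value of the constant satisfies an arithmetic condition. In the other direction, Haddad~\cite{Haddad} used a power series expansion around a ball to construct approximate counterexamples, whose tangent sections are constant up to a very small error. Does an exact counterexample exist? If so, are the section volumes at which uniqueness fails rare or common?

We answer both questions. The obstacle in passing from approximate to exact solutions is that the linearised problem has small divisors, so the implicit function theorem is not available. Moreover, the section volume is a non-local function of the body, and a Newton scheme has to invert its derivative at bodies that are not balls.

Our starting point is the method of Kieburg and Zhang~\cite{KZ} for stable random matrices. A linear statistic $\mathrm{Tr}\,\Xi X$ of a unitarily invariant Hermitian matrix $X$ can be studied through the diagonal entries of $X$ alone. The \emph{derivative principle}~\cite{Faraut,CDKW,KZ} then converts the distribution of the diagonal entries into that of the eigenvalues. A section volume is, up to normalisation, the density of such a linear statistic. On $\Herm(2)\simeq\R^4$ the principle therefore replaces a three-dimensional section by a planar cap weighted with the Vandermonde determinant. One more derivative leaves a relation between the two ends of a chord. Chord relations of this type are familiar for bodies of revolution, cf.~\cite{NRZ,HR}. What we exploit is that the linearisation of this one factorises around every solution.

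The factorisation follows the Lagrangian approach to invariant curves of Salamon and Zehnder~\cite{SZ} and of Levi and Moser~\cite{LM}. Their theorems need a non-degenerate twist. Our twist is proportional to the Vandermonde determinant, so it changes sign along the curve we are looking for. We get past its zeros because every function that has to be divided by it is antisymmetric in the two eigenvalues.

\subsection{Main Results and Outline of the Article}

Our main result answers the problem in the negative, already in its first case.

\begin{theorem}[Counterexample to the Barker--Larman Problem]\label{thm:main}
There is an origin-symmetric convex body of revolution $K\subset\R^4$, with real-analytic boundary of positive curvature and with $B$ in its interior, such that $K$ is not a ball and all tangent sections of $K$ have the same volume.
\end{theorem}

If that volume is $A$, then the centred ball of radius $(1+(3A/4\pi)^{2/3})^{1/2}$ has the same section volumes as $K$.

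In Sec.~\ref{s2} we describe a body of revolution by its \emph{profile} $\psi$. This means that its radial function is $1/\cos\psi(\varphi)$, where $\varphi$ is the angle with the axis. We then derive the difference equation. Sec.~\ref{s3} solves it approximately near a dense set of balls, and Sec.~\ref{s4} corrects the approximate solutions to exact ones. The outcome is the following more precise statement.

\begin{theorem}[Families of Counterexamples]\label{thm:family}
Let $p,q$ be coprime integers with $q$ odd and $0<2p<q$, and put $\psi_0=\pi p/q$. For small $r>0$ the compact set
\begin{equation}\label{Omega}
\Omega_r=\bigl\{\delta\in[-r,r]:\ |\sin k(\psi_0+\delta)|\ge r^2k^{-2}\ \text{for all integers }k\ge1\bigr\}
\end{equation}
has measure at least $2r-6r^2$. If $r$ is small enough, then for every $\delta\in\Omega_r$ there is a body as in Theorem~\ref{thm:main} with profile
\begin{equation}\label{profile}
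\psi(\varphi)=\psi_0+\delta\Bigl(2\,\frac{\sin q\varphi}{\sin\varphi}-1\Bigr)+O(\delta^2)
\end{equation}
and section volume
\begin{equation}\label{volume}
A(\delta)=\frac{4\pi}{3}\tan^3\psi_0-4\pi\,\frac{\tan^2\psi_0}{\cos^2\psi_0}\,\delta+O(\delta^2).
\end{equation}
The estimate~\eqref{profile} is uniform for $|\mathrm{Im}\,\varphi|<1/4$, and the remainder in~\eqref{volume} has Lipschitz constant $O(r)$ on $\Omega_r$. The implied constants depend only on $p$ and $q$.
\end{theorem}

Both theorems are proven in subsection~\ref{s4.3}, along with the next corollary. It shows that some restriction on the section volume, as in~\cite{HR}, is needed in every range of volumes.

\begin{corollary}[Abundance of Counterexamples]\label{cor}
Every centred ball of radius larger than one in $\R^4$ is a $C^\infty$ limit of bodies as in Theorem~\ref{thm:main}. Every open interval in $(0,\infty)$ contains a compact set of positive Lebesgue measure that consists of section volumes of such bodies.
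\end{corollary}

Sec.~\ref{s5} illustrates the construction at the ball of radius two, and Sec.~\ref{s6} lists what remains open.

\section{Sections of Invariant Bodies}\label{s2}

\subsection{Invariant Bodies and their Profiles}

We identify $\R^4$ with the space $\Herm(2)$ of matrices
\[
X=\begin{pmatrix}x+y&z\\ \bar z&x-y\end{pmatrix},\qquad x,y\in\R,\quad z\in\C,
\]
with squared norm $\frac12\mathrm{Tr}\,X^2=x^2+y^2+|z|^2$. Unitary conjugation fixes $x$ and acts on $(y,z)$ by all rotations of $\R^3$. The invariant bodies are thus the bodies of revolution about the line through the identity matrix. On the plane $z=0$ of diagonal matrices, the Vandermonde determinant of the eigenvalues is $\pm2y$.

\begin{definition}[Profile]
A profile is a smooth, even, $\pi$-periodic function $\psi:\R\to(0,\pi/2)$ with $|\psi'|<1$. We write $K_\psi$ for the star body with radial function $1/\cos\psi(\varphi)$, where $\varphi$ is the angle with the identity matrix, and $P$ for its intersection with the plane $z=0$.
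\end{definition}

The body $K_\psi$ is invariant and origin-symmetric, and it contains $B$ in its interior. The planar set $P$ is symmetric in both coordinate axes. Diagonalising the unit normal, we can move any hyperplane tangent to $B$ to
\[
\Pi_\theta=\{X:\ x\cos\theta+y\sin\theta=1\},\qquad 0\le\theta\le\pi .
\]

\subsection{Derivative Principle}

For a sufficiently regular invariant ensemble on $\Herm(N)$, the derivative principle states that the densities of the eigenvalues and of the diagonal entries satisfy
\[
f_{\rm eig}(\lambda)=\frac{1}{\prod_{j=0}^Nj!}\,\Delta(\lambda)\Delta(-\partial_\lambda)f_{\rm diag}(\lambda),
\]
where $\Delta$ is the Vandermonde determinant. It holds for general invariant measures in the sense of distributions~\cite[Theorem 1]{KZ}. We only need $N=2$ and the Lebesgue measure on $K_\psi$, and we include the short proof of this case.

\begin{proposition}[Derivative Principle for Tangent Sections]\label{prop:der}
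For a profile $\psi$ and $\theta\in\R$ put
\[
M(\theta)=\int_{P\cap\{x\cos\theta+y\sin\theta\ge1\}}y\dv x\dv y .
\]
Then $\mathrm{vol}_3(K_\psi\cap\Pi_\theta)=2\pi M(\theta)/\sin\theta$ for $0<\theta<\pi$. In particular, if $K_\psi$ is convex and
\begin{equation}\label{goal}
M'(\theta)=\mu\cos\theta\qquad\text{for all }\theta
\end{equation}
with a constant $\mu$, then all tangent sections of $K_\psi$ have volume $2\pi\mu$.
\end{proposition}

\begin{proof}
Integrating out the off-diagonal entry gives
\[
f_{\rm diag}(x,y):=\int_\C 1_{K_\psi}(x,y,z)\dv^2z=2\pi\int_{|y|}^\infty t\,1_P(x,t)\dv t=2\pi\int_y^\infty t\,1_P(x,t)\dv t .
\]
The last step uses that the integrand is odd in $t$. This is the derivative principle $-\partial_yf_{\rm diag}=2\pi y\,1_P$ in integrated form.

The section volume is the integral of $f_{\rm diag}$ over the line $x\cos\theta+y\sin\theta=1$. The length element on this line is $\mathrm dx/\sin\theta$, and the formula follows. By symmetry $M(0)=0$, so~\eqref{goal} gives $M=\mu\sin\theta$. For a convex body the cases $\theta=0,\pi$ follow by continuity.
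\end{proof}

\subsection{Two Expressions for the Cap Moment}

Define
\begin{equation}\label{wHG}
w(s)=\frac{\sin s}{\cos^4s},\qquad
H(\theta,s)=\int_0^s\sin(\theta+t)w(t)\dv t,\qquad
G_k(s)=\int_0^s\sin(kt)w(t)\dv t .
\end{equation}
Explicitly, $H(\theta,s)=\frac12\sin\theta\tan^2s+\frac13\cos\theta\tan^3s$ and $G_1(s)=\frac13\tan^3s$.

We also use the characters $\chi_k(\varphi)=\sin k\varphi/\sin\varphi$ of $\mathrm{SU}(2)$. They are orthonormal for $\langle f,g\rangle=\frac1\pi\int_0^{2\pi}fg\sin^2\varphi\dv\varphi$, and
\begin{equation}\label{CG}
\chi_k\chi_l=\chi_{|k-l|+1}+\chi_{|k-l|+3}+\dots+\chi_{k+l-1}.
\end{equation}
For odd $k$ we have $\chi_k=1+2\cos2\varphi+\dots+2\cos(k-1)\varphi$. These functions form a basis of the even $\pi$-periodic trigonometric polynomials.

Since $|\psi'|<1$, each of the two equations $s=\psi(\theta\pm s)$ has a unique solution $s=\psi_\pm(\theta)$. The line $x\cos\theta+y\sin\theta=1$ meets $P$ in a chord whose ends have the polar angles $\theta\pm\psi_\pm(\theta)$.

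\begin{lemma}[Local and Spectral Form]\label{lem:forms}
For every profile,
\begin{align}
M'(\theta)&=H\bigl(\theta,\psi_+(\theta)\bigr)-H\bigl(\theta,-\psi_-(\theta)\bigr)\label{local}\\
&=2\sum_{k\ \mathrm{odd}}\langle\chi_k,G_k\circ\psi\rangle\cos k\theta .\label{spectral}
\end{align}
\end{lemma}

\begin{proof}
Write the polar radius of a point outside the unit disc as $1/\cos s$. Then $y\dv x\dv y=\sin\varphi\,w(s)\dv s\dv\varphi$, and the cap is given by $|\varphi-\theta|\le s\le\psi(\varphi)$. Hence
\[
M(\theta)=\frac13\int_{\theta-\psi_-}^{\theta+\psi_+}\Bigl(\frac1{\cos^3\psi(\varphi)}-\frac1{\cos^3(\varphi-\theta)}\Bigr)\sin\varphi\dv\varphi .
\]
The integrand vanishes at both limits, so differentiation gives~\eqref{local}.

The function $M$ is smooth and odd, and $M(\theta+\pi)=-M(\theta)$. Its Fourier series therefore contains only $\sin k\theta$ with $k$ odd. By Fubini's theorem,
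\[
\int_0^{2\pi}M(\theta)\sin k\theta\dv\theta
=\int_0^{2\pi}\!\!\int_0^{\psi(\varphi)}\frac2k\sin k\varphi\,\sin ks\,\sin\varphi\,w(s)\dv s\dv\varphi
=\frac{2\pi}k\langle\chi_k,G_k\circ\psi\rangle,
\]
which gives~\eqref{spectral}.
\end{proof}

\subsection{The Difference Equation}

Each end of a tangent chord is the start of another one. We look for a parametrisation $\theta(\alpha)$ of the chords in which this step is a rotation $\alpha\mapsto\alpha+2\omega$. For $\omega\in(0,\pi/2)$ put
\[
Df(\alpha)=\frac{f(\alpha+\omega)-f(\alpha-\omega)}2,\qquad
Sf(\alpha)=\frac{f(\alpha+\omega)+f(\alpha-\omega)}2,\qquad
f^\pm(\alpha)=f(\alpha\pm2\omega).
\]
Note that
\begin{equation}\label{DS}
D\sin k\alpha=\sin k\omega\,\cos k\alpha,\qquad S\sin k\alpha=\cos k\omega\,\sin k\alpha .
\end{equation}
For an odd $\pi$-periodic function $v$ and a number $\mu$, we set $\theta(\alpha)=\alpha+v(\alpha)$ and
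\begin{equation}\label{E}
E(v,\mu)=H\Bigl(\theta,\frac{\theta^+-\theta}2\Bigr)-H\Bigl(\theta,\frac{\theta^--\theta}2\Bigr)-\mu\cos\theta .
\end{equation}
We have $H(-\theta,-s)=H(\theta+\pi,s)=-H(\theta,s)$. Hence $E$ is even in $\alpha$ and changes sign under $\alpha\mapsto\alpha+\pi$. In other words, it is a series in $\cos k\alpha$ with $k$ odd.

\begin{lemma}[Reduction to a Difference Equation]\label{lem:red}
Let $\psi$ be a profile with $|\psi'|\le1/2$, and let $v$ be real. Suppose that $\psi$ and $D\theta$ take their values in a compact interval $J\subset(0,\pi/2)$. Then
\[
\sup_\R\bigl|E(v,\mu)-(M'\circ\theta-\mu\cos\theta)\bigr|\le C_J\sup_\R|D\theta-\psi\circ S\theta| .
\]
\end{lemma}

\begin{proof}
Let $d$ be the supremum on the right. Put $s_\pm=D\theta(\alpha\pm\omega)=\pm(\theta^\pm-\theta)/2$. Then $S\theta(\alpha\pm\omega)=\theta\pm s_\pm$, so $|s_\pm-\psi(\theta\pm s_\pm)|\le d$. The function $s\mapsto s-\psi(\theta\pm s)$ has derivative at least $1/2$, and therefore $|s_\pm-\psi_\pm(\theta)|\le2d$. Now compare~\eqref{E} with~\eqref{local}.
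\end{proof}

\section{Approximate Solutions}\label{s3}

From now on $\psi_0=\pi p/q$ is fixed as in Theorem~\ref{thm:family}, so that $q\ge3$. We write
\[
\omega=\psi_0+\delta,\qquad \mu_0=\tfrac23\tan^3\psi_0,\qquad c_0=2\sin\psi_0\,w(\psi_0)=\frac{2\tan^2\psi_0}{\cos^2\psi_0}.
\]
A positive integer $k$ is called \emph{resonant} if $q$ divides $k$, that is, if $\sin k\psi_0=0$.

\subsection{Expansion of the Profile}

The idea of solving the problem order by order near a ball is due to Haddad~\cite{Haddad}. The spectral form~\eqref{spectral} gives a short way to do this for all $p/q$ at once.

\begin{lemma}[Formal Profile]\label{lem:u}
There is a formal series $u(\varepsilon,\varphi)=\sum_{j\ge1}\varepsilon^ju_j(\varphi)$ of even $\pi$-periodic real trigonometric polynomials, with $u_1=2\chi_q-1$, such that
\begin{equation}\label{formal1}
\langle\chi_k,G_k(\psi_0+u)\rangle=0\qquad\text{for all odd }k\ge3 .
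\end{equation}
\end{lemma}

\begin{proof}
Since $\langle\chi_k,1\rangle=0$, equation~\eqref{formal1} reads
\[
G_k'(\psi_0)\langle\chi_k,u\rangle+\tfrac12G_k''(\psi_0)\langle\chi_k,u^2\rangle+\dots=0 .
\]
The coefficient $G_k'(\psi_0)=\sin(k\psi_0)w(\psi_0)$ vanishes exactly for resonant $k$. In that case $G_k''(\psi_0)=\pm k\,w(\psi_0)\ne0$. We choose $u_j$ so that the non-resonant equations hold at order $\varepsilon^j$ and the resonant ones at order $\varepsilon^{j+1}$.

For $j=1$ the non-resonant equations hold because $u_1$ involves only $\chi_1$ and $\chi_q$. By~\eqref{CG},
\[
u_1^2=4(\chi_1+\chi_3+\dots+\chi_{2q-1})-4\chi_q+\chi_1 .
\]
This is orthogonal to $\chi_q,\chi_{3q},\dots$, so the resonant equations hold too.

Let $j\ge2$ and suppose that $u_1,\dots,u_{j-1}$ are known. Set $\langle\chi_1,u_j\rangle=0$. The non-resonant equations at order $\varepsilon^j$ prescribe $\langle\chi_k,u_j\rangle$ for non-resonant $k\ge3$. The resonant equations at order $\varepsilon^{j+1}$ prescribe $\langle\chi_k,u_1u_j\rangle$ for resonant $k$. Each prescribed value is a combination of pairings of $\chi_k$ with products of at most $j+1$ of the known polynomials, so it vanishes for large $k$.

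If $k$ and $l$ are odd and resonant, then $k-l\in2q\Z$. By~\eqref{CG}, the product $\chi_q\chi_l$ contains $\chi_l$ once and contains no other resonant character. Hence $\langle\chi_k,u_1\chi_l\rangle$ equals $1$ for $k=l$ and $0$ otherwise. The resonant equations thus determine the resonant coefficients of $u_j$, and only finitely many of them are non-zero.
\end{proof}

\subsection{Conjugation to a Rotation}

Next we solve $D\theta=\psi\circ S\theta$ formally.

\begin{lemma}[Formal Conjugation]\label{lem:v}
There are real formal series $\varepsilon=\sum_{j\ge1}\varepsilon_j\delta^j$ and $v=\sum_{j\ge1}\delta^jv_j$, where the $v_j$ are odd $\pi$-periodic trigonometric polynomials, such that
\begin{equation}\label{formal2}
\delta+Dv=u(\varepsilon,\alpha+Sv).
\end{equation}
Moreover $\varepsilon_1=1$ and
\begin{equation}\label{v1}
v_1=4\sum_{k=2,4,\dots,q-1}\frac{\sin k\alpha}{\sin k\psi_0}+\text{terms with frequencies in }2q\Z .
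\end{equation}
\end{lemma}

\begin{proof}
Expand $D=D_0+\delta D_1+\dots$ and $S=S_0+\delta S_1+\dots$ by means of~\eqref{DS}. Every coefficient in~\eqref{formal2} is a cosine polynomial with even frequencies. The even resonant frequencies are the positive multiples of $2q$. For these, $D_0\sin k\alpha=0$ and $D_1\sin k\alpha=k\cos k\alpha$.

At first order the equation is
\begin{equation}\label{first}
1+D_0v_1=\varepsilon_1u_1=\varepsilon_1\bigl(1+4\cos2\alpha+\dots+4\cos(q-1)\alpha\bigr).
\end{equation}
This gives $\varepsilon_1=1$ and~\eqref{v1}, and it leaves the resonant part of $v_1$ free. At order $j\ge2$ the equation is
\[
D_0v_j+D_1v_{j-1}=\varepsilon_ju_1+u_1'\,S_0v_{j-1}+f_j,
\]
where $f_j$ depends only on $\varepsilon_1,\dots,\varepsilon_{j-1}$ and $v_1,\dots,v_{j-2}$. Assume that these are known, together with the non-resonant part of $v_{j-1}$.

Consider first the resonant frequencies of the equation. The terms $D_0v_j$ and $\varepsilon_ju_1$ do not contribute to them. Neither does the product of $u_1'$ with the resonant part of $S_0v_{j-1}$, since $u_1'$ has only the frequencies $2,\dots,q-1$. So these frequencies determine the resonant part of $v_{j-1}$ through $D_1v_{j-1}$. This choice does not affect the equations of lower order. The constant term then determines $\varepsilon_j$, because $u_1$ has mean value one. Finally, the remaining frequencies determine the non-resonant part of $v_j$.
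\end{proof}

\begin{proposition}[Approximate Solution]\label{prop:approx}
Let $\hat v=\sum_{j=1}^{16}\delta^jv_j$. There is a real-analytic function $\hat\mu(\delta)=\mu_0-c_0\delta+O(\delta^2)$ such that $E(\hat v,\hat\mu)$ is holomorphic in $(\delta,\alpha)$ for small $|\delta|$ and $|\mathrm{Im}\,\alpha|<2$, and is divisible by $\delta^{17}$.
\end{proposition}

\begin{proof}
Truncate $u$ and $\varepsilon$ after order $16$ as well, and let $\hat\psi=\psi_0+\hat u(\hat\varepsilon(\delta),\cdot)$ be the resulting profile. Put $\hat\mu=2\langle1,G_1\circ\hat\psi\rangle$. Its expansion follows from $2G_1'(\psi_0)=c_0$ and $\langle1,u_1\rangle=-1$.

For this profile, $M'(\theta)-\hat\mu\cos\theta$ is real-analytic in $(\delta,\theta)$ by~\eqref{local}. By~\eqref{spectral} and Lemma~\ref{lem:u}, each of its Fourier coefficients is $O(\delta^{17})$. Its Taylor coefficients in $\delta$ therefore vanish up to order $16$.

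By Lemma~\ref{lem:v}, the function $\hat\theta=\alpha+\hat v$ satisfies $D\hat\theta-\hat\psi\circ S\hat\theta=O(\delta^{17})$. Lemma~\ref{lem:red} now gives $E(\hat v,\hat\mu)=O(\delta^{17})$ for real $\delta$ and $\alpha$. Holomorphy is clear from~\eqref{E}, and the identity theorem extends the divisibility to complex $\alpha$.
\end{proof}

\section{Exact Solutions}\label{s4}

\subsection{Factorisation of the Linearised Equation}

Let $\mathrm dE[h]$ be the derivative of $E$ with respect to $v$ in the direction $h$. A prime denotes the derivative in $\alpha$. Define the \emph{twist}
\begin{equation}\label{T}
T(\alpha)=2\sin\bigl(S\theta(\alpha)\bigr)\,w\bigl(D\theta(\alpha)\bigr)\,\theta'(\alpha-\omega)\,\theta'(\alpha+\omega).
\end{equation}
The following identity is the one used in~\cite{LM}, adapted to our equation.

\begin{lemma}[Factorisation]\label{lem:fac}
For every function $g$,
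\[
\theta'\bigl(\mathrm dE[\theta'g]-gE'\bigr)=D(T\,Dg).
\]
\end{lemma}

\begin{proof}
View $E$ as a function of $\theta$, $\theta^+$ and $\theta^-$. By~\eqref{wHG}, and because $w$ is odd,
\[
\frac{\partial E}{\partial\theta^\pm}=\frac12\sin\Bigl(\frac{\theta+\theta^\pm}2\Bigr)\,w\Bigl(\pm\frac{\theta^\pm-\theta}2\Bigr),
\qquad\text{so}\qquad
\theta'\,(\theta^\pm)'\,\frac{\partial E}{\partial\theta^\pm}=\frac14T(\alpha\pm\omega).
\]
The terms with $\partial E/\partial\theta$ cancel in $\mathrm dE[\theta'g]-gE'$. The left-hand side of the claim is therefore
\[
\tfrac14T(\alpha+\omega)(g^+-g)+\tfrac14T(\alpha-\omega)(g^--g).
\]
Since $g^\pm-g=\pm2Dg(\alpha\pm\omega)$, this equals $D(T\,Dg)$.
\end{proof}

The twist vanishes at $\alpha\in\pi\Z$, where the two eigenvalues coincide. We write $T=\tau\sin\alpha$, so that $\tau$ is even and $\pi$-periodic. For a series $f=\sum_{k\,\mathrm{odd}}f_k\cos k\alpha$ we define
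\begin{equation}\label{Q}
Qf=\sum_{k\ \mathrm{odd}}\frac{f_k}{\sin k\omega}\,\chi_k,\qquad\text{so that}\qquad D(\sin\alpha\;Qf)=f .
\end{equation}
Thus $D(T\,Dg)=f$ holds as soon as $Dg=\tau^{-1}Qf$, and the zeros of $T$ have dropped out.

To solve the last equation for $g$, its right-hand side must have mean value zero. We will arrange this by varying $\mu$. With the notation $[f]=\frac1{2\pi}\int_0^{2\pi}f\dv\alpha$, this requires that
\begin{equation}\label{Lambda}
\Lambda(v)=\bigl[\tau^{-1}Q(\theta'\cos\theta)\bigr]
\end{equation}
does not vanish.

\subsection{The Newton Iteration}

Fix $\gamma\in(0,1]$ and a set $\Omega$ of real values of $\delta$ such that
\begin{equation}\label{dio}
|\sin k\omega|\ge\gamma k^{-2}\qquad\text{for all }k\ge1\text{ and }\delta\in\Omega .
\end{equation}
We treat all $\delta\in\Omega$ at once, using the weighted Lipschitz norms that are customary in KAM theory. Let $f=(f_\delta)_{\delta\in\Omega}$ be a family of $2\pi$-periodic functions that are holomorphic for $|\mathrm{Im}\,\alpha|<\rho$ and real for real $\alpha$. Put
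\[
\|f\|_\rho=\sup_{\delta,\alpha}|f_\delta(\alpha)|+\gamma\sup_{\delta\ne\tilde\delta,\ \alpha}\frac{|f_\delta(\alpha)-f_{\tilde\delta}(\alpha)|}{|\delta-\tilde\delta|},
\qquad
\tn f_\rho=\|f\|_\rho+\|f'\|_\rho+\|f''\|_\rho .
\]
The norm $\|\cdot\|_\rho$ is complete and submultiplicative. For families of numbers, such as $\mu$ or $\delta$ itself, we omit the index. In this subsection all constants $C$ depend only on $\psi_0$.

We need three linear estimates, for $0<\sigma<\rho\le1$. First, Cauchy's inequality and the mean value theorem give
\begin{equation}\label{lin1}
\|f'\|_{\rho-\sigma}\le\sigma^{-1}\|f\|_\rho,\qquad
\|f(\cdot+j\omega)\|_\rho\le\|f\|_\rho+2\|f'\|_\rho\quad(|j|\le2).
\end{equation}
Second, $|\sin\alpha|\ge\frac2\pi\,\mathrm{dist}(\alpha,\pi\Z)$ for complex $\alpha$. An odd $\pi$-periodic $f$ vanishes on $\pi\Z$, so it satisfies
\begin{equation}\label{lin2}
\|f/\sin\alpha\|_\rho\le\tfrac\pi2\|f'\|_\rho .
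\end{equation}
Third, \eqref{dio} gives $\|1/\sin k\omega\|\le2k^5/\gamma$. The Fourier coefficients of $f$ satisfy $\|f_k\|\le2e^{-k\rho}\|f\|_\rho$, and $\|\chi_k\|_{\rho-\sigma}\le ke^{k(\rho-\sigma)}$. Summing over $k$, we find
\begin{equation}\label{lin3}
\|Qf\|_{\rho-\sigma}\le C\gamma^{-1}\sigma^{-7}\|f\|_\rho,\qquad
\|D^{-1}f\|_{\rho-\sigma}\le C\gamma^{-1}\sigma^{-7}\|f\|_\rho .
\end{equation}
In the second bound $f$ is even and $\pi$-periodic with $[f]=0$, and $D^{-1}f=\sum_kf_k\sin k\alpha/\sin k\omega$ is odd and $\pi$-periodic.

We turn to the non-linear terms. Consider the quantities
\[
\delta,\quad \mu-\mu_0,\quad v,\quad v',\quad v^\pm,\quad Sv,\quad Dv,\quad Sv/\sin\alpha,\quad v'(\cdot\pm\omega).
\]
Apart from the first two, they are linear in $v$, and by~\eqref{lin1} and~\eqref{lin2} their norms are at most $\pi\tn v_\rho$. Each of $E$, $\theta'\cos\theta$ and $1/\tau$ is a fixed function of $\alpha$ and of these quantities. This function is holomorphic and bounded when $|\mathrm{Im}\,\alpha|<1$ and the quantities lie in a small polydisc around zero. For $1/\tau$ this follows from
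\[
\frac{\sin(S\theta)}{\sin\alpha}=\cos(Sv)+\cos\alpha\,\frac{\sin(Sv)}{Sv}\,\frac{Sv}{\sin\alpha},
\]
which also shows that $\tau=2w(\psi_0)\neq0$ at the centre of the polydisc.

The corresponding power series converge in the submultiplicative norm. Hence there is an $\eta\in(0,1/2)$, depending only on $\psi_0$, with the following property. Assume $\|\delta\|\le\eta$ and $1/2\le\rho\le1$, and call $(v,\mu)$ \emph{$\rho$-admissible} if $v$ is odd and $\pi$-periodic and
\[
\tn v_\rho+\|\mu-\mu_0\|\le\eta .
\]
On this convex set, the maps $E$, $\theta'\cos\theta$ and $1/\tau$, with values measured in $\|\cdot\|_\rho$, are bounded by $C$ together with their first and second derivatives in $(v,\mu)$. Using~\eqref{lin3} with $\sigma=1/4$, we get for admissible arguments
\begin{equation}\label{LamLip}
\|\Lambda(v)\|\le C\gamma^{-1},\qquad \|\Lambda(v)-\Lambda(\tilde v)\|\le C\gamma^{-1}\tn{v-\tilde v}_{1/2}.
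\end{equation}

\begin{lemma}[One Newton Step]\label{lem:step}
Let $(v,\mu)$ be $\rho$-admissible, with $|\Lambda(v)|\ge1/(4c_0)$ on $\Omega$. Put $e=\|E(v,\mu)\|_\rho$, and let $\sigma>0$ satisfy $\rho-3\sigma\ge1/2$. Then there are an odd $\pi$-periodic $h$ and a family of numbers $m$ with
\begin{equation}\label{step1}
\tn h_{\rho-3\sigma}+\|m\|\le C\gamma^{-4}\sigma^{-16}e .
\end{equation}
If $(v+h,\mu+m)$ is $(\rho-3\sigma)$-admissible, then
\begin{equation}\label{step2}
\|E(v+h,\mu+m)\|_{\rho-3\sigma}\le C\gamma^{-8}\sigma^{-32}e^2 .
\end{equation}
\end{lemma}

\begin{proof}
Both $\theta'E$ and $\theta'\cos\theta$ are cosine series with odd frequencies, so $Q$ applies to them. Set
\[
m=\frac{[\tau^{-1}Q(\theta'E)]}{\Lambda(v)},\qquad
f=\theta'(m\cos\theta-E),\qquad
g=D^{-1}(\tau^{-1}Qf),\qquad h=\theta'g .
\]
The choice of $m$ gives $[\tau^{-1}Qf]=0$. Hence $g$ is well defined, and $g$ and $h$ are odd and $\pi$-periodic.

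The lower bound on $|\Lambda|$ and~\eqref{LamLip} imply $\|1/\Lambda\|\le C\gamma^{-1}$. So $\|m\|$ and $\|f\|_\rho$ are at most $C\gamma^{-2}e$. Two applications of~\eqref{lin3} yield $\|g\|_{\rho-2\sigma}\le C\gamma^{-4}\sigma^{-14}e$, and Cauchy's inequality gives~\eqref{step1}.

By~\eqref{Q} we have $D(T\,Dg)=f$. Lemma~\ref{lem:fac} turns this into
\[
E+\mathrm dE[h]-m\cos\theta=gE' .
\]
The left-hand side is the first-order Taylor polynomial of $E(v+h,\mu+m)$. Therefore
\[
\|E(v+h,\mu+m)\|_{\rho-3\sigma}\le\|g\|_{\rho-2\sigma}\,\sigma^{-1}e+C\bigl(\tn h_{\rho-3\sigma}+\|m\|\bigr)^2,
\]
which proves~\eqref{step2}.
\end{proof}

\begin{proposition}[From Approximate to Exact Solutions]\label{prop:KAM}
There is a constant $c>0$, depending only on $\psi_0$, with the following property. Assume~\eqref{dio} and $\|\delta\|\le\eta$. Let $v$ be odd and $\pi$-periodic, and suppose that
\[
\tn v_1+\|\mu-\mu_0\|\le\frac\eta2,\qquad
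\inf_\Omega|\Lambda(v)|\ge\frac1{2c_0},\qquad
e_0:=\|E(v,\mu)\|_1\le c\gamma^8 .
\]
Then there is a $\frac12$-admissible pair $(v_*,\mu_*)$ with $E(v_*,\mu_*)=0$ and
\[
\tn{v_*-v}_{1/2}+\|\mu_*-\mu\|\le C\gamma^{-4}e_0 .
\]
\end{proposition}

\begin{proof}
Put $\sigma_n=2^{-n}/12$, $\rho_0=1$ and $\rho_{n+1}=\rho_n-3\sigma_n$, so that $\rho_n$ decreases to $1/2$. Apply Lemma~\ref{lem:step} repeatedly with these parameters. We show by induction that the $n$th pair is $\rho_n$-admissible, satisfies $|\Lambda|\ge1/(4c_0)$, and has an error $e_n\le2^{-33n}e_0$ in the norm $\|\cdot\|_{\rho_n}$.

Suppose this holds up to $n$. By~\eqref{step1}, the corrections made in steps $0,\dots,n$ have total norm at most
\begin{equation}\label{total}
C\gamma^{-4}\sum_{j\ge0}2^{16j-33j}e_0\le C'\gamma^{-4}e_0\le C'c\gamma^4 .
\end{equation}
For small $c$ the next pair is therefore admissible. By~\eqref{LamLip}, its value of $\Lambda$ differs from the initial one by at most $1/(4c_0)$. Finally, \eqref{step2} gives
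\[
e_{n+1}\le C''\gamma^{-8}2^{32n-66n}e_0^2\le C''c\,2^{-34n}e_0\le2^{-33(n+1)}e_0
\]
once $C''c\le2^{-33}$. This completes the induction. The corrections are summable by~\eqref{total}, and the limit has the stated properties.
\end{proof}

\subsection{Proofs of the Main Results}\label{s4.3}

We now take $\Omega=\Omega_r$ and $\gamma=r^2$. One hypothesis of Proposition~\ref{prop:KAM} still has to be checked. The resonant frequency $q$ contributes to it at leading order.

\begin{lemma}[Non-degeneracy]\label{lem:nondeg}
Uniformly for $\delta\in\Omega_r$ we have $\Lambda(\hat v)=-1/c_0+O(r)$.
\end{lemma}

\begin{proof}
On the strip $|\mathrm{Im}\,\alpha|<1$,
\[
\hat\theta'\cos\hat\theta=(\sin\hat\theta)'=\cos\alpha+\delta\,(v_1\cos\alpha)'+\delta^2b(\alpha)+O(\delta^3),
\]
where $b$ is a trigonometric polynomial that does not depend on $\delta$. We apply $Q$ term by term and estimate on the real line.

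By~\eqref{lin3}, used for a single $\delta$, the remainder contributes $O(|\delta|^3/r^2)=O(r)$. For fixed $k$, the factor $1/\sin k\omega$ is $O(1/|\delta|)$, and it is $O(1)$ unless $k$ is resonant. So $\delta^2b$ and the non-resonant part of $\delta(v_1\cos\alpha)'$ also contribute $O(r)$.

By~\eqref{v1}, the only resonant term of $(v_1\cos\alpha)'$ is $2q\cos q\alpha/\sin((q-1)\psi_0)$. Furthermore $\sin((q-1)\psi_0)=-(-1)^p\sin\psi_0$ and $\sin q\omega=(-1)^p\sin q\delta$. Hence
\[
Q(\hat\theta'\cos\hat\theta)=\frac{1-2\chi_q}{\sin\psi_0}+O(r).
\]
The claim follows from $[\chi_q]=1$ and $\tau=2w(\psi_0)+O(r)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:family}]
For $0<t\le1$, the set of $\omega\in[0,\pi]$ with $|\sin k\omega|<t$ has measure $2\arcsin t\le\pi t$. Thus $[-r,r]\setminus\Omega_r$ has measure at most $\pi r^2\sum_kk^{-2}\le6r^2$. In particular $\Omega_r$ is non-empty for small $r$. The condition with $k=q$ shows that
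\begin{equation}\label{away}
|\delta|\ge r^2/q^3\qquad\text{on }\Omega_r .
\end{equation}

The norms $\|\delta\|$, $\tn{\hat v}_1$ and $\|\hat\mu-\mu_0\|$ are $O(r)$. Proposition~\ref{prop:approx} gives $\|E(\hat v,\hat\mu)\|_1=O(r^{17})$, which is smaller than $c\gamma^8=cr^{16}$ for small $r$. By Lemma~\ref{lem:nondeg}, Proposition~\ref{prop:KAM} applies. It yields a solution of $E(v_*,\mu_*)=0$ with
\begin{equation}\label{close}
\tn{v_*-\hat v}_{1/2}+\|\mu_*-\hat\mu\|=O(r^9).
\end{equation}
By~\eqref{away}, the right-hand side is $O(\delta^2)$ for every $\delta\in\Omega_r$.

Fix $\delta\in\Omega_r$ and put $\theta=\alpha+v_*$. The maps $\theta$ and $S\theta$ are analytic diffeomorphisms of $\R$ that commute with $\alpha\mapsto-\alpha$ and $\alpha\mapsto\alpha+\pi$. Since $Sv_*$ and its derivative are $O(\delta)$ for $|\mathrm{Im}\,\alpha|<1/2$, the inverse of $S\theta$ is holomorphic for $|\mathrm{Im}\,\varphi|<1/4$ and equals $\varphi+O(\delta)$ there. Define
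\[
\psi=D\theta\circ(S\theta)^{-1}.
\]
This function is even and $\pi$-periodic. From $D\theta=\psi_0+\delta+Dv_*$ and~\eqref{first} we obtain $\psi=\psi_0+\delta u_1+O(\delta^2)$, which is~\eqref{profile}. In particular $\psi$ is a profile with $|\psi'|\le1/2$.

Being even and periodic, $\psi$ is a holomorphic function of $\cos\varphi$ on a fixed neighbourhood of $[-1,1]$. On the unit sphere of $\Herm(2)$, $\cos\varphi$ is the coordinate $x$. The radial function of $K_\psi$ is therefore real-analytic, and it differs from the constant $1/\cos\psi_0$ by $O(\delta)$ in every $C^j$ norm. So $K_\psi$ is convex with positive curvature when $r$ is small. Since $\delta\ne0$ and $u_1$ is not constant, $\psi$ is not constant. The origin-symmetric body $K_\psi$ is thus not a ball.

By construction $D\theta=\psi\circ S\theta$. Lemma~\ref{lem:red} shows that $M'\circ\theta-\mu_*\cos\theta=E(v_*,\mu_*)=0$. As $\theta$ is onto, \eqref{goal} holds. By Proposition~\ref{prop:der}, all tangent sections of $K_\psi$ have the volume $A(\delta)=2\pi\mu_*$.

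Formula~\eqref{volume} follows from the expansion of $\hat\mu$. On $\Omega_r$, the function $\hat\mu-\mu_0+c_0\delta$ has Lipschitz constant $O(r)$, and $\mu_*-\hat\mu$ has Lipschitz constant $O(r^7)$ by~\eqref{close}. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The angles $\psi_0=\pi p/q$ with odd $q$ are dense in $(0,\pi/2)$. As $r\to0$, the bodies of Theorem~\ref{thm:family} converge in $C^\infty$ to the ball of radius $1/\cos\psi_0$. A diagonal argument gives the first claim.

Given an open interval, choose $\psi_0$ so that $\frac{4\pi}3\tan^3\psi_0$ lies in it. For small $r$ the compact set $A(\Omega_r)$ lies in the interval, and $|A(\delta)-A(\tilde\delta)|\ge\pi c_0|\delta-\tilde\delta|$ on $\Omega_r$. Hence $A(\Omega_r)$ has measure at least $\pi c_0(2r-6r^2)>0$.
\end{proof}

\section{Example}\label{s5}

The simplest choice is $p/q=1/3$, which corresponds to the ball of radius two. The bodies of Theorem~\ref{thm:family} then have the radial function and section volume
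\[
2+2\sqrt3\,\delta\,(1+4\cos2\varphi)+O(\delta^2),\qquad A=4\sqrt3\,\pi-48\pi\delta+O(\delta^2).
\]

This example shows where a natural argument for uniqueness breaks down. The ball with the same section volume has the constant profile $\psi_c=\pi/3-\delta+O(\delta^2)$. The section at $\theta=0$ is a three-dimensional ball, so the two boundaries must meet at $\varphi=\psi_c$. For the next chord, $\theta=2\psi_c$, we therefore have $\psi_-=\psi_c$. Equations~\eqref{goal} and~\eqref{local} then read
\[
H(\theta,\psi_+)=H(\theta,\psi_c).
\]
Suppose this forced $\psi_+=\psi_c$, here and at every later chord. For irrational $\psi_c/\pi$ the common boundary points would be dense, and the body would be the ball.

However, $\partial_sH(\theta,s)$ vanishes at $\theta+s=\pi$, where the end of the chord is a multiple of the identity. Near this point the equation has two roots. For the ball, the chord ends at the polar angle $\pi-3\delta+O(\delta^2)$. Our body takes the other root, $\psi_+=\pi/3+5\delta+O(\delta^2)$, and its chord ends at $\pi+3\delta+O(\delta^2)$. The zero of the Vandermonde determinant is thus what allows the two boundaries to separate.

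\section{Concluding Remarks}\label{s6}

We have shown that the volumes of the tangent sections do not determine a convex body in $\R^4$. Uniqueness fails even for analytic, origin-symmetric bodies, and even when one of the two bodies is a ball. After rescaling, Corollary~\ref{cor} also gives counterexamples in which the hyperplanes pass arbitrarily close to the centre, although central sections do determine a symmetric body. The proof uses only finitely many terms of the formal series, and we make no claim about their convergence.

Our result does not decide the problem in dimensions other than four. On $\Herm(N)$ the derivative principle has order $N(N-1)/2$, and only for $N=2$ does it lead to the scalar difference equation~\eqref{E}. Other dimensions would need a replacement for Lemma~\ref{lem:fac}.

In dimension four, it remains to describe exactly the section volumes that force a ball. Corollary~\ref{cor} shows that the complementary set has positive measure in every interval. A finer description would require following the families of Theorem~\ref{thm:family} away from the ball, with estimates that are uniform in $q$.

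\begin{thebibliography}{99}

\bibitem{BL} J.~A. Barker and D.~G. Larman, Determination of convex bodies by certain sets of sectional volumes, \emph{Discrete Math.} \textbf{241} (2001), 79--96.

\bibitem{CDKW} M. Christandl, B. Doran, S. Kousidis and M. Walter, Eigenvalue distributions of reduced density matrices, \emph{Comm. Math. Phys.} \textbf{332} (2014), 1--52.

\bibitem{Faraut} J. Faraut, Rayleigh theorem, projection of orbital measures and spline functions, \emph{Adv. Pure Appl. Math.} \textbf{6} (2015), 261--283.

\bibitem{Gardner} R.~J. Gardner, \emph{Geometric Tomography}, 2nd ed., Cambridge University Press, 2006.

\bibitem{Haddad} J. Haddad, An approximate counterexample to the Barker--Larman problem in dimension 4, arXiv:2609.10257 (2026).

\bibitem{HR} J. Haddad and D. Ryabogin, On convex bodies with constant non-central sections, arXiv:2605.00299 (2026).

\bibitem{KZ} M. Kieburg and J. Zhang, Stable distributions and domains of attraction for unitarily invariant Hermitian random matrix ensembles, arXiv preprint (2021).

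\bibitem{KO} \'A. Kurusa and T. \'Odor, Characterizations of balls by sections and caps, \emph{Beitr. Algebra Geom.} \textbf{56} (2015), 459--471.

\bibitem{LM} M. Levi and J. Moser, A Lagrangian proof of the invariant curve theorem for twist mappings, \emph{Proc. Sympos. Pure Math.} \textbf{69} (2001), 733--746.

\bibitem{NRZ} F. Nazarov, D. Ryabogin and A. Zvavitch, An asymmetric convex body with maximal sections of constant volume, \emph{J. Amer. Math. Soc.} \textbf{27} (2014), 43--68.

\bibitem{SZ} D. Salamon and E. Zehnder, KAM theory in configuration space, \emph{Comment. Math. Helv.} \textbf{64} (1989), 84--132.

\bibitem{Yaskin} V. Yaskin, Unique determination of convex polytopes by non-central sections, \emph{Math. Ann.} \textbf{349} (2011), 647--655.

\bibitem{YZ} V. Yaskin and N. Zhang, Non-central sections of convex bodies, \emph{European J. Combin.} \textbf{62} (2017).

\end{thebibliography}

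\end{document}
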